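\documentclass[11pt]{amsart}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\pH}{{}^{p}\mathcal{H}}

\begin{document}
\title[Integral decomposition of the Hitchin fibration]{Decomposition of the Hitchin fibration\\ with integral and modular coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h$ be the Hitchin fibration for stable Higgs bundles of coprime rank and degree, and let $r$ be its relative dimension. We prove that the relative hard Lefschetz theorem for $h$ holds with $\BF_\ell$-coefficients exactly when $\ell>r$, and that it holds over $\BZ[1/r!]$. The same is true for the fibrations attached to one-dimensional sheaves on del Pezzo and K3 surfaces. We then obtain the decomposition of the direct image into intersection complexes over $\BZ[1/r!]$: on the whole base for twisted Higgs bundles and for del Pezzo surfaces, and on the reduced locus for ordinary Higgs bundles.

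The proof of hard Lefschetz uses no weights. It propagates the theorem from the smooth fibers across each stratum of the base by means of local actions of compact tori.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{The Hitchin fibration}
Fix a smooth projective complex curve $C$ of genus $g\geq 2$, coprime integers $n\geq 1$ and $d$, and a line bundle $L$ with $L=K_C$ or $\deg L>2g-2$. The stable pairs $(\mathcal E,\ \mathcal E\to\mathcal E\otimes L)$ of rank $n$ and degree $d$ form a smooth variety $M$. The characteristic polynomial defines a proper map \cite{Ni}
\[
h:M\to B=\bigoplus_{i=1}^nH^0(C,L^{i}),
\]
whose fibers have dimension $r=n(g-1)+1+\binom n2\deg L$ \cite{La,CL}.

By \cite{BBD}, the complex $Rh_*\BQ$ satisfies relative hard Lefschetz and is a sum of shifted intersection complexes. Its supports were determined by Ng\^o \cite{Ng} and Chaudouard--Laumon \cite{CL} when $\deg L>2g-2$, and by de Cataldo--Heinloth--Migliorini \cite{dCHM} over the locus of reduced spectral curves when $L=K_C$.

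These results rest on the theory of weights. They persist with $\BF_\ell$-coefficients for all but finitely many primes $\ell$, but their proofs do not say which primes must be excluded. For a general proper map such primes can be large. The decomposition theorem fails modulo $\ell$ for an elliptic surface with a fiber of type $I_\ell$, and for Bott--Samelson resolutions the bad primes grow exponentially with the rank \cite{Wi}. The modular theory of \cite{JMW} treats semismall maps and even maps, and $h$ is neither. We address the problem of finding the bad primes for $h$; we know of no earlier explicit bound valid in all ranks.

\subsection{Main results}\label{main}
By the spectral correspondence, $M$ is a moduli space of one-dimensional sheaves on the surface $S=\mathrm{Tot}(L)$, and $h$ is the Fitting support map. We treat two compact analogs at the same time.

Let $S$ be a del Pezzo or K3 surface with a polarization $H$. Let $B=|\beta|$ be an ample linear system containing a smooth curve of genus $r\geq2$, and let $\chi$ be coprime to $H\cdot\beta$. Let $M$ be the moduli space of $H$-stable one-dimensional sheaves of class $\beta$ and Euler characteristic $\chi$. It is smooth and projective, and the fibers of the support map $h:M\to B$ have dimension $r$ \cite{Yu}.

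We call $\deg L>2g-2$ and del Pezzo surfaces the \emph{Fano cases}, and $L=K_C$ and K3 surfaces the \emph{symplectic cases}. The coefficient ring $\Lambda$ is always a field or a ring $\BZ[1/N]$. We put $K=Rh_*\Lambda[\dim M]$.

\begin{thm}\label{thmA}
In all four cases, the following are equivalent.
\begin{enumerate}
\item[(i)] The integer $r!$ is invertible in $\Lambda$.
\item[(ii)] There is a class $\eta\in H^2(M,\Lambda)$ such that
\[
\eta^m:\pH^{-m}(K)\xrightarrow{\simeq}\pH^m(K),\qquad\forall m\geq0.
\]
\end{enumerate}
When they hold, $K\simeq\bigoplus_m\pH^m(K)[-m]$, and the perverse sheaves $\pH^m(K)$ have no $\Lambda$-torsion.
\end{thm}

Let $B^\circ\subset B$ be the locus of smooth curves, and let $\mathbb V$ be the local system on $B^\circ$ formed by their first cohomology groups with coefficients in $\Lambda$. A \emph{rational support} is the support of a simple summand of some $\pH^m(Rh_*\BQ)$.

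\begin{thm}\label{thmB}
Assume that $r!$ is invertible in $\Lambda$.
\begin{enumerate}
\item[(a)] In the Fano cases,
\[
Rh_*\Lambda[\dim B]\simeq\bigoplus_{i=0}^{2r}\mathrm{IC}\big(\textstyle\bigwedge^i\mathbb V\big)[-i].
\]
\item[(b)] In the symplectic cases, if $\Lambda$ is a field, the support of any simple subobject or quotient of $\pH^m(K)$ is a rational support.
\item[(c)] Let $L=K_C$. Let $B'\subset B$ be the complement of those rational supports, if any, that consist of non-reduced curves. Then $K|_{B'}$ is a direct sum of shifted intermediate extensions of local systems. In particular this holds over the locus of reduced spectral curves.
\end{enumerate}
\end{thm}

Theorem \ref{thmA} answers the question for hard Lefschetz completely. Theorem \ref{thmB} falls short of a complete answer for the decomposition theorem in the following respects. In (c) we do not show that $B'=B$; this is a question about rational coefficients, and we refer to \cite{MM,Ch} for related work in degree zero. We do not prove the analog of (c) for K3 surfaces. We also make no claim that the local systems are semisimple modulo $\ell$, or that the bound in Theorem \ref{thmB} is optimal.

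\subsection{Consequences for the singular fibers}

\subsubsection{Independence of the degree}
With rational coefficients, the support theorems of \cite{CL,MS,Yu} show that $Rh_*\BQ$ is independent of $d$, or of $\chi$, in the Fano cases. We can now include torsion.

\begin{cor}\label{corA}
In the Fano cases, $Rh_*\BZ[1/r!]$ is independent of the coprime integer $d$, respectively $\chi$. Hence so are the groups $H^*(h^{-1}(b),\BZ[1/r!])$, for every $b\in B$.
\end{cor}

\subsubsection{Invariant cycles}
The local invariant cycle theorem fails modulo $\ell$ at a fiber of type $I_\ell$. For our fibrations it holds when $\ell>r$.

\begin{cor}\label{corB}
Assume that $r!$ is invertible in $\Lambda$. Let $b\in B$ in the Fano cases, or $b\in B'$ if $L=K_C$. For a small ball $U$ around $b$, the specialization map
\[
H^i(h^{-1}(b),\Lambda)\to H^0\big(U\cap B^\circ,\textstyle\bigwedge^i\mathbb V\big)
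\]
is surjective for all $i$.
\end{cor}

\subsection{Relation to earlier methods}
We remove the abelian part of each fiber by a factorization which is a topological form of Ng\^o's freeness lemma \cite{Ng}. The dimension count in Section \ref{count} is that of \cite{CL,MS}. Induction on strata by means of links and intersection forms goes back to de Cataldo--Migliorini \cite{dCM}, where it relies on Hodge theory. The new step is Proposition \ref{core}: under a bound on stalks and costalks, hard Lefschetz extends across a point for formal reasons. Section \ref{nodal} uses a periodic version of a calculation of Hausel--Swartz \cite{HS}; the relevance of the cographic matroid to the Hitchin fibration was found in \cite{dCHM}.

\section{Lefschetz complexes}

\subsection{Conventions}
We use the classical topology and the middle perversity. A bounded graded object $A=\bigoplus A^m$ of an abelian category, with an endomorphism $\eta$ of degree $2$, is \emph{Lefschetz} if $\eta^m:A^{-m}\to A^m$ is an isomorphism for all $m\geq0$. A constructible complex $K$ with a morphism $\eta:K\to K[2]$ is \emph{Lefschetz} if $\bigoplus_m\pH^m(K)$ is. By a theorem of Deligne \cite{De}, valid for any bounded $t$-structure, a Lefschetz complex is isomorphic to $\bigoplus_m\pH^m(K)[-m]$.

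\subsection{Tensor products}
Let $k$ be a field, and let $\omega\in\bigwedge^2k^{2a}$ be nondegenerate. We write $W$ for the exterior algebra of $k^{2a}$, placed in degrees $[-a,a]$ and equipped with multiplication by $\omega$.

\begin{lem}\label{tensor}
Let $(A,\eta_0)$ be a graded object of a $k$-linear abelian category, concentrated in degrees $[-u,u]$. Assume $(u+a)!\neq0$ in $k$. Then $A$ is Lefschetz if and only if $(A\otimes W,\ \eta_0\otimes1+1\otimes\omega)$ is.
\end{lem}

\begin{proof}
Let $J_s=\BZ[x]/(x^{s+1})$, with $x^i$ in degree $2i-s$. It is an $\mathfrak{sl}_2$-module with $e=x$ and $f(x^i)=i(s-i+1)x^{i-1}$. On the part of degree $-m$ of $J_{m+2i}$, the operator $f^me^m$ acts by $((m+i)!/i!)^2$. By the Clebsch--Gordan rule over $\BQ$, the determinant of $f^me^m$ on $(J_s\otimes J_t)^{-m}$ is a product of integers in $[1,s+t]$. So $J_s\otimes J_t\otimes k$ is Lefschetz if $(s+t)!\neq0$ in $k$.

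The Lefschetz vector spaces are the direct sums of modules $J_s\otimes k$. A symplectic basis exhibits $W$ as the $a$-th tensor power of $(J_1\oplus J_0\oplus J_0)\otimes k$. Hence $W$ is Lefschetz, and so is $J_s\otimes W$ for $s\leq u$.

By the embedding theorem for abelian categories, we may apply an exact faithful $k$-linear functor and assume that $A$ is a vector space. It is then a direct sum of modules $(J_s\otimes k)[t]$ with $s\leq u$. Such a summand is Lefschetz exactly when $t=0$, and the same is true of its tensor product with $W$.
\end{proof}

\subsection{Extension across a point}
Let $V$ be a complex ball with center $b$, and let $i:\{b\}\to V$ and $j:V\smallsetminus\{b\}\to V$ be the inclusions.

\begin{prop}\label{core}
Let $K$ be a constructible complex on $V$ over a field, with a morphism $\eta:K\to K[2]$. Assume that $j^*K$ is Lefschetz and that
\begin{equation}\label{bounds}
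H^t(i^*K)=0\ \text{ for }t>0,\qquad H^t(i^!K)=0\ \text{ for }t<0.
\end{equation}
Then $\pH^m(K)\simeq j_{!*}j^*\,\pH^m(K)$ for all $m\neq0$, and $K$ is Lefschetz.
\end{prop}

\begin{proof}
Write $j^*K\simeq\bigoplus_sQ^s[-s]$ with $Q^s$ perverse. Let $\mathsf H^t=H^t(i^*Rj_*j^*K)$ be the cohomology of the link. The truncations ${}^p\tau_{\leq s}j^*K$ define a filtration $P_s$ on it, with
\[
\mathrm{Gr}_s\mathsf H^t=H^{t-s}(i^*Rj_*Q^s).
\]
Since $j^*K$ is Lefschetz, we have $\eta^s:\mathrm{Gr}_{-s}\mathsf H^{t-2s}\xrightarrow{\simeq}\mathrm{Gr}_s\mathsf H^t$ for $s\geq0$. The restriction map $\rho:H^t(i^*K)\to\mathsf H^t$ commutes with $\eta$. Its cokernel embeds in $H^{t+1}(i^!K)$, so $\rho$ is surjective for $t\leq-2$.

Fix $m\geq1$. For $s\geq m$, every element of $\mathrm{Gr}_s\mathsf H^{m-1}$ is represented by $\eta^sx$ with $x$ of degree $m-1-2s\leq-2$. Such a representative lies in the image of $\rho$. Descending induction on $s$ gives
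\begin{equation}\label{span}
\mathsf H^{m-1}=\mathrm{im}(\rho)+P_{m-1}\mathsf H^{m-1}.
\end{equation}

The map $K\to Rj_*j^*K$ induces a morphism from the first of the triangles
\[
j_!j^*K\to K\to i_*i^*K\xrightarrow{+1},\qquad j_!j^*K\to Rj_*j^*K\to i_*i^*Rj_*j^*K\xrightarrow{+1}
\]
to the second. Let $\partial:i_*\mathsf H^{m-1}\to\pH^m(j_!j^*K)$ be the connecting map of the second triangle. Its restriction to $P_{m-1}$ factors through $\pH^m(j_!\,{}^p\tau_{\leq m-1}j^*K)$, which vanishes because $j_!$ is right $t$-exact. By (\ref{span}), the maps $\partial$ and $\partial\rho$ therefore have the same image. As $H^m(i^*K)=0$, we obtain
\[
\pH^m(K)=\mathrm{coker}(\partial\rho)=\mathrm{coker}(\partial)
=\bigoplus_s\mathrm{im}\big(\pH^{m-s}(j_!Q^s)\to\pH^{m-s}(Rj_*Q^s)\big).
\]
In the last sum the source vanishes for $s<m$, and the target vanishes for $s>m$. The remaining term is $j_{!*}Q^m$.

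The hypotheses are preserved by Verdier duality, which gives the case $m\leq-1$. Finally, for $m\geq1$, the map $\eta^m:\pH^{-m}(K)\to\pH^m(K)$ is a morphism of intermediate extensions which is invertible away from $b$. It is therefore invertible.
\end{proof}

\section{Torus actions}\label{tori}

In this section $f:X\to B$ is a proper surjective morphism of smooth equidimensional complex varieties, all of whose fibers have dimension $r=\dim X-\dim B$. We assume that $2$ and $r!$ are invertible in $\Lambda$. We fix $\eta\in H^2(X,\Lambda)$ and put $K=Rf_*\Lambda[\dim X]$.

\subsection{Regular pairs}
An \emph{$\eta$-torus} at $b\in B$ is a compact torus $T$ acting continuously on $f^{-1}(U)$, for some open neighborhood $U$ of $b$, such that:
\begin{enumerate}
\item[(i)] $T$ preserves the fibers of $f$; and
\item[(ii)] the pullback of $\eta$ under the orbit map $t\mapsto tx$ is a perfect alternating form $\omega$ on $H_1(T,\Lambda)$, independent of $x$.
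\end{enumerate}
We call $(f,\eta)$ \emph{regular} if every irreducible locally closed subvariety $Z\subset B$ contains a point with an $\eta$-torus of dimension $2a$, where $a\geq r-\mathrm{codim}\,Z$.

\begin{thm}\label{criterion}
If $(f,\eta)$ is regular, then $K$ is Lefschetz and the $\pH^m(K)$ have no $\Lambda$-torsion.
\end{thm}

\subsection{Factorization}

\begin{lem}\label{factor}
Let $T$ be an $\eta$-torus of dimension $2a$ over $U$, and let $\bar f:f^{-1}(U)/T\to U$ be the induced map. Put $K_0=R\bar f_*\Lambda[\dim X-a]$ and $W=H^*(T,\Lambda)[a]$. Then there is an isomorphism
\[
K|_U\simeq K_0\otimes W
\]
under which $\eta=\eta_0\otimes1+1\otimes\omega$, for some $\eta_0:K_0\to K_0[2]$.
\end{lem}

\begin{proof}
Put $Y=f^{-1}(U)$, and let $q:Y\to Y/T$ be the quotient map. Pull back $\eta$ under the action $T\times Y\to Y$, and take the slant product with $\gamma\in H_1(T,\Lambda)$. This gives a class in $H^1(Y,\Lambda)$ whose pullback under any orbit map is the contraction of $\omega$ with $\gamma$. Since $\omega$ is perfect, we find classes $\alpha_1,\dots,\alpha_{2a}\in H^1(Y,\Lambda)$ which pull back to one fixed basis of $H^1(T,\Lambda)$ under every orbit map.

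Each orbit $O$ is a quotient torus of $T$, and $H^1(O,\Lambda)\to H^1(T,\Lambda)$ is surjective. So $\dim O=2a$ and this map is bijective. The square-free monomials $\alpha_J$ thus restrict to a basis of $H^*(O,\Lambda)$. By proper base change they define an isomorphism
\begin{equation}\label{LH}
\bigoplus_J\Lambda[-|J|]\xrightarrow{\simeq}Rq_*\Lambda.
\end{equation}
In particular we can write
\[
\eta=q^*\eta'+\sum_s\alpha_s\,q^*\beta_s+\tfrac12\sum_{s,t}\omega_{st}\,\alpha_s\alpha_t.
\]
Solve $\sum_t\omega_{st}\gamma_t=\beta_s$ in $H^1(Y/T,\Lambda)$, and replace $\alpha_s$ by $\alpha_s+q^*\gamma_s$. This does not change the restrictions to orbits, and it removes the middle term. So $\eta=q^*\eta_0+\frac12\sum\omega_{st}\alpha_s\alpha_t$ for some class $\eta_0$.

A morphism from a shift of $\Lambda$ to $Rq_*\Lambda$ is determined by its class in $H^*(Y,\Lambda)$. Hence (\ref{LH}) identifies $\eta$ with $\eta_0\otimes1+1\otimes\omega$. Now apply $R\bar f_*$.
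\end{proof}

\subsection{Normal slices}\label{slices}
Assume from now on that $(f,\eta)$ is regular. Fix algebraic Whitney stratifications for which $f$ is a stratified map, with connected strata. Let $Z\subset B$ be a stratum of codimension $c$. Choose $b\in Z$ with an $\eta$-torus of dimension $2a\geq2(r-c)$, and a small normal slice $V$ to $Z$ at $b$. On complexes constructible for the stratification, the functor $(-)|_V[-\dim Z]$ is $t$-exact. We denote the image of $K$ by $K_V$, and we keep the name $K_0$ for the image of $K_0$. Thus
\[
K_V\simeq K_0\otimes W.
\]

Since $f^{-1}(V)$ is a complex manifold of dimension $c+r$, we have
\[
H^t(i^*K_V)=H^{c+r+t}(X_b,\Lambda),\qquad H^t(i^!K_V)=H_{c+r-t}(X_b,\Lambda).
\]
The extreme degrees $\pm a$ of $W$ have rank one, and $c+r+a\geq2r$. It follows that $K_0$ satisfies (\ref{bounds}), and that
\begin{equation}\label{top}
H^0(i^*K_0)=H^{c+r+a}(X_b,\Lambda),\qquad H^0(i^!K_0)=H_{c+r+a}(X_b,\Lambda).
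\end{equation}
Over a field, $K$ lies in perverse degrees $[-r,r]$, by the bound on the fiber dimension and by duality. Hence $K_0$ lies in perverse degrees $[-(r-a),r-a]$, and Lemma \ref{tensor} applies to $\bigoplus_m\pH^m(K_0)$.

\subsection{Proof of Theorem \ref{criterion}}
First let $\Lambda$ be a field. We argue by induction on the codimension of the stratum $Z$. By induction, $K_V$ is Lefschetz on $V\smallsetminus\{b\}$; this is vacuous for $c=0$. By Lemma \ref{tensor}, the same is true of $K_0$. Proposition \ref{core} shows that $K_0$ is Lefschetz on $V$, and Lemma \ref{tensor} then shows that $K_V$ is. So the kernels and cokernels of the maps $\eta^m$ vanish along $Z$. This proves the theorem over a field. It also shows that
\begin{equation}\label{clean}
H^0(i^*\,\pH^m(K_0))=H^0(i^!\,\pH^m(K_0))=0,\qquad\forall m\neq0.
\end{equation}

Now let $\Lambda=\BZ[1/N]$, and let $\ell\nmid N$ be a prime. The pair $(f,\eta)$ remains regular over $\BF_\ell$, and we have exact sequences of perverse sheaves
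\[
0\to\pH^m(K_0)/\ell\to\pH^m(K_0\otimes^L\BF_\ell)\to\pH^{m+1}(K_0)[\ell]\to0.
\]
Suppose that $\bigoplus_m\pH^m(K)[\ell]\neq0$, and take for $Z$ a stratum which is open in its support. Then the objects $\pH^m(K_0)[\ell]$ are supported at $b$, and one of them is nonzero. By (\ref{clean}) over $\BF_\ell$, only $m=1$ is possible.

Put $Q=\pH^1(K_0)$. The subobjects $Q[\ell^e]$ correspond to submodules of the finitely generated module $H^0(i^!Q)$, so they stabilize to a nonzero subobject $Q_\infty$. The quotient $Q/Q_\infty$ has no $\ell$-torsion. Therefore
\[
0\neq Q_\infty/\ell\hookrightarrow Q/\ell\hookrightarrow\pH^1(K_0\otimes^L\BF_\ell),
\]
which contradicts (\ref{clean}) over $\BF_\ell$.

So the $\pH^m(K)$ are torsion-free, and their formation commutes with reduction modulo $\ell$. The cone of $\eta^m:\pH^{-m}(K)\to\pH^m(K)$ has finitely generated stalk cohomology and vanishes modulo every $\ell\nmid N$. Hence it is zero. \qed

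\smallskip
The same reduction shows that $K_0$ is Lefschetz and satisfies (\ref{clean}) over $\BZ[1/N]$.

\subsection{Intersection forms}
Let $\Lambda=\BZ[1/N]$, and put $Q^m=\pH^m(K_0)$. Under a splitting $K_0\simeq\bigoplus Q^m[-m]$, the natural map
\[
\varphi:H^0(i^!K_0)\to H^0(i^*K_0)
\]
is a direct sum of maps indexed by $m$. Let $\varphi_Z:H^0(i^!Q^0)\to H^0(i^*Q^0)$ be the summand with $m=0$.

\begin{prop}\label{forms}
\begin{enumerate}
\item[(a)] The source and the target of $\varphi_Z$ are free of the same finite rank. Their formation commutes with base change from $\Lambda$ to any field.
\item[(b)] They vanish if $a>r-c$. They also vanish if $c>0$ and $X_b$ is irreducible.
\item[(c)] Suppose that $\varphi_Z$ is bijective for all strata $Z$ in an open union of strata $B'$. Then $K|_{B'}$ is a sum of shifted intermediate extensions of local systems on the strata with $\varphi_Z\neq0$. The same holds after base change to any field.
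\end{enumerate}
\end{prop}

\begin{proof}
(a) The modules in (\ref{top}) are zero if $a>r-c$. Otherwise they are free on the $r$-dimensional components of $X_b$. In both cases they commute with base change, and so do their direct summands. By (\ref{clean}), the map
\begin{equation}\label{total}
\bigoplus_mH^0(i^!\,\pH^m(K_V))\to\bigoplus_mH^0(i^*\,\pH^m(K_V))
\end{equation}
is $\varphi_Z\otimes W$. Over $\BQ$ its source and target are dual, since $K_V$ is self-dual. So the ranks agree.

(b) The first claim was just observed. For the second we may assume $a=r-c$ and work over $\BQ$. We have $H^{-2c}(i^*K_0)=H^0(X_b)\neq0$. Only $Q^{-c}$ can contribute to this group, because $Q^m=0$ for $m<-c$ and perverse sheaves on $V$ have stalks in degrees $\geq-c$. Since $Q^{-c}\simeq Q^c$, the summand $H^{-c}(i^*Q^c)$ of $H^0(i^*K_0)=H^{2r}(X_b)$ is nonzero. If $X_b$ is irreducible and $c>0$, there is no room for the summand with $m=0$.

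(c) Let $P=\pH^m(K)$, and add the strata one at a time. Let $\iota$ be the inclusion of the closed stratum being added. Since (\ref{total}) is bijective, the composite
\[
\iota_*\,\pH^0(\iota^!P)\to P\to\iota_*\,\pH^0(\iota^*P)
\]
is an isomorphism. It splits off a shifted local system on that stratum. The complement has no subobject or quotient supported there, so it is an intermediate extension. By (a), the argument applies equally over any field.
\end{proof}

\section{One-dimensional sheaves}

We return to the map $h:M\to B$ of Section \ref{main}, and assume that $r!$ is invertible in $\Lambda$. Note that $r\geq2$. Let $\CC\to B$ be the family of curves. For $b\in B$, write $\CC_b=\sum_{i=1}^sm_iC_i$ with the $C_i$ distinct and integral. Let $\nu_i:\widetilde C_i\to C_i$ be the normalization, of genus $g_i$, and put $a(b)=\sum_ig_i$.

\subsection{The theta class}
By coprimality there is a universal sheaf $\CF$ on $S\times M$. Let $\chi$ be the Euler characteristic of its members. For a line bundle $D$ on $S$, put $\lambda(D)=c_1(\det Rp_{M*}(\CF\otimes D))$. Take $D=K_S(\CC_{b_0})$ for some $b_0\in B$; it has degree $2r-2$ on every $\CC_b$. We define
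\[
\eta=-\lambda(\CO_S)+\frac{\chi}{2r-2}\big(\lambda(D)-\lambda(\CO_S)\big)\in H^2(M,\Lambda).
\]
This class is unchanged when $\CF$ is tensored with a line bundle from $M$.

\subsection{Unitary local systems}

\begin{lem}\label{mult}
If $g_i\geq1$, then $m_i\leq r$.
\end{lem}

\begin{proof}
For spectral curves, $m_i\leq n<r$. On a K3 surface $C_i$ moves, so $r=\dim|\beta|\geq\dim|m_iC_i|\geq m_i$. On a del Pezzo surface we have $C_i^2\geq1$ by adjunction, and $h^0(\CO_{\CC_b})=1$ by Kodaira vanishing. Hence
\[
r=h^1(\CO_{\CC_b})\geq h^1(\CO_{m_iC_i})\geq p_a(m_iC_i)\geq1+\tbinom{m_i}2\geq m_i.\qedhere
\]
\end{proof}

\begin{prop}\label{torus}
Every $b\in B$ has an $\eta$-torus of dimension $2a(b)$.
\end{prop}

\begin{proof}
Topologically, $\CC_b$ is obtained from $\bigsqcup\widetilde C_i$ by identifying finitely many points. So $H^1(\CC_b,\BZ)\to\bigoplus H^1(\widetilde C_i,\BZ)$ is surjective. By properness, a basis of the target lifts to $H^1(\CC_U,\BZ)$ for a small neighborhood $U$ of $b$. The lifts define a homomorphism
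\[
T_\BC=(\BC^*)^{2a(b)}\to H^1(\CC_U,\BC^*),
\]
and thus a holomorphic family $\CL$ of flat line bundles on $\CC_U$. These have degree zero on every component of every curve. Tensoring with them preserves stability and support, so $T_\BC$ acts holomorphically on $h^{-1}(U)$ over $U$. Let $T\subset T_\BC$ be the maximal compact subgroup. It maps isomorphically onto $\prod_i\mathrm{Jac}(\widetilde C_i)$.

Let $F\in h^{-1}(b)$. The pullback of $\eta$ under the orbit map of $F$ can be computed with the family $F\otimes\CL$. In the Grothendieck group of coherent sheaves on $\CC_b$, both $F$ and $F\otimes D$ equal $\sum m_i[\nu_{i*}\CO]$ plus a combination of points. Points contribute nothing to $c_1(\det R\Gamma(-\otimes\CL))$, since $\CL$ is trivial on $\{x\}\times T_\BC$. By Grothendieck--Riemann--Roch, $\nu_{i*}\CO$ contributes $-\theta_i$, where $\theta_i$ is the principal polarization of $\mathrm{Jac}(\widetilde C_i)$. Therefore $\eta$ pulls back to
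\[
\omega=\sum_im_i\theta_i,
\]
which is perfect over $\Lambda$ by Lemma \ref{mult}.

The pullback is a locally constant function of the point of $h^{-1}(U)$. As $h$ is proper, it equals $\omega$ everywhere after shrinking $U$.
\end{proof}

\subsection{A dimension count}\label{count}

\begin{prop}\label{severi}
Let $Z\subset B$ be irreducible and locally closed, and let $b\in Z$ be general. Then $a(b)\geq r-\mathrm{codim}\,Z$. In the Fano cases the inequality is strict unless $\CC_b$ is integral.
\end{prop}

\begin{proof}
After a generically finite base change, each $C_i$ moves in a family of integral curves of geometric genus $g_i$. The dimension of $Z$ is at most the sum of the dimensions of the images of these families in the Hilbert scheme of $S$. At a general point, the tangent space of such an image embeds in the space of sections of the normal sheaf of $\widetilde C_i\to S$ modulo torsion \cite{AC}. That sheaf embeds in $K_{\widetilde C_i}\otimes\nu_i^*K_S^{-1}$. So
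\[
\dim Z\leq\sum_ih^0\big(K_{\widetilde C_i}\otimes\nu_i^*K_S^{-1}\big).
\]
In the symplectic cases this reads $\dim Z\leq a(b)$, and $\dim B=r$.

In the Fano cases put $k_i=-K_S\cdot C_i>0$. Riemann--Roch gives $\dim Z\leq\sum_i(g_i-1+k_i)$ and $\dim B=r-1+\sum_im_ik_i$. Hence
\[
a(b)-(r-\mathrm{codim}\,Z)\geq(s-1)+\sum_i(m_i-1)k_i.\qedhere
\]
\end{proof}

\section{Nodal spectral curves}\label{nodal}

In this section $L=K_C$ and $\Lambda=\BZ[1/N]$, with $r!$ invertible. Fix a partition $n=n_1+\dots+n_s$ with $s\geq2$. Let $Z$ be the stratum which is dense in the locus of unions of spectral curves of degrees $n_1,\dots,n_s$.

For general $b\in Z$, the curve $\CC_b$ is nodal with $s$ smooth components \cite{dCHM}. Let $\Gamma$ be its dual graph, with oriented edge set $E$. Then $c=\mathrm{codim}\,Z=b_1(\Gamma)=r-a(b)$, and
\begin{equation}\label{edges}
|E|=(2g-2)\sum_{i<j}n_in_j<r.
\end{equation}

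\begin{prop}\label{nodalform}
At such a point $b$, the cokernel of $\varphi$ is torsion-free.
\end{prop}

\subsection{The fiber}
The fiber $h^{-1}(b)$ is a compactified Jacobian of Oda--Seshadri for a nondegenerate stability parameter. We recall its structure from \cite{OS,Al}.

Let $x_e$, for $e\in E$, be the coordinate functions on $H_1(\Gamma,\BR)\subset\BR^E$. A \emph{basis} is a subset $I\subset E$ such that $(x_e)_{e\in I}$ is a system of coordinates. The dual vectors $(z_e)_{e\in I}$ then form a $\BZ$-basis of $H_1(\Gamma,\BZ)$. For suitable constants $c_e$, the hyperplanes $x_e\in c_e+\BZ$ form a simple periodic arrangement. The hyperplanes through a vertex are indexed by a basis, called its \emph{type}. There is one vertex of each type modulo $H_1(\Gamma,\BZ)$.

The $\mathrm{Pic}^0(\CC_b)$-orbits in $h^{-1}(b)$ correspond to the cells modulo $H_1(\Gamma,\BZ)$. A chamber $\Delta$ gives an irreducible component. Its normalization is a bundle over $\prod\mathrm{Jac}(C_i)$ whose fiber is the toric variety of $\Delta$. Transversally to the orbit of a vertex of type $I$, the fiber is
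\[
\prod_{e\in I}\{u_ev_e=0\},
\]
and its $2^c$ branches correspond to the adjacent chambers. The torus $T_\Gamma=H^1(\Gamma,U(1))$ acts on the two axes indexed by $e$ with the weights $\pm z_e$.

\subsection{Localization}
Orient $H_1(\Gamma,\BR)$. Let $\Delta$ be a polytope whose facets lie on hyperplanes of the arrangement. At a vertex $v$ of $\Delta$ of type $\{e_1,\dots,e_c\}$, let $\epsilon_tx_{e_t}$, with $\epsilon_t=\pm1$, be the inward normals. Define
\[
\mathsf n(\Delta)=\sum_v\mathrm{sgn}\det(\epsilon_1x_{e_1},\dots,\epsilon_cx_{e_c})\;e_1\wedge\dots\wedge e_c.
\]
This lies in the sublattice $\mathsf C\subset\bigwedge^c\BZ^E$ spanned by the bases. We equip $\mathsf C$ with the standard inner product.

\begin{lem}\label{local}
In the bases of \textup{(\ref{top})} given by the chambers, the matrix of $\varphi$ is $\big(\langle\mathsf n(\Delta),\mathsf n(\Delta')\rangle\big)_{\Delta,\Delta'}$, up to a global sign.
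\end{lem}

\begin{proof}
The torus $T$ of Proposition \ref{torus} acts freely on $h^{-1}(b)$, as one sees by pulling sheaves back to the normalization modulo torsion. For a small slice $V$, the quotient $Y=h^{-1}(V)/T$ is therefore an oriented manifold of real dimension $4c$. By Lemma \ref{factor}, $\varphi$ is the intersection form of $Y$ on the images $Y_\Delta$ of the components of $h^{-1}(b)$.

The torus $T_\Gamma$ acts on $Y$ by tensoring with local systems. Its fixed points over $b$ are the vertices. At the vertex of type $I$, the tangent space of $Y$ is the complex normal space of the corresponding orbit, with weights $\pm z_e$ for $e\in I$. In particular these fixed points are isolated.

The branch with signs $(\epsilon_e)$ has normal Euler class $\prod_e(-\epsilon_ez_e)$. By the localization formula, a pair of branches at a vertex contributes
\[
\frac{\prod_e(-\epsilon_ez_e)\prod_e(-\epsilon'_ez_e)}{\prod_e(-z_e^2)}=(-1)^c\prod_e\epsilon_e\prod_e\epsilon'_e
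\]
to $Y_\Delta\cdot Y_{\Delta'}$. The sum of these contributions is $(-1)^c\langle\mathsf n(\Delta),\mathsf n(\Delta')\rangle$.
\end{proof}

\subsection{The lattice of cycles}
The lattice $\mathsf C$ is the top chain group of the independence complex of the matroid $(x_e)_{e\in E}$. Let $\partial$ be the boundary map of the augmented chain complex, and put $\mathsf Z=\ker(\partial|_{\mathsf C})$.

\begin{lem}\label{cycles}
The vectors $\mathsf n(\Delta)$ of the chambers span $\mathsf Z$. The inner product on $\mathsf Z\otimes\Lambda$ is perfect.
\end{lem}

\begin{proof}
Labeling each facet of $\Delta$ by its index in $E$ maps the simplicial sphere dual to $\Delta$ to the independence complex. The image of the fundamental cycle is $\mathsf n(\Delta)$. So $\mathsf n(\Delta)\in\mathsf Z$.

Choose one hyperplane for each $e\in E$, and let $\Omega$ be a bounded region of this finite simple arrangement. Then $\mathsf n(\Omega)=\sum_{\Delta\subset\Omega}\mathsf n(\Delta)$. Indeed, at a vertex of the periodic arrangement which is not a vertex of $\Omega$, some sign $\epsilon_e$ is unconstrained, and the contributions cancel.

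The independence complex has reduced homology only in the top degree \cite{Bj}, so Zaslavsky's formula \cite{Za} shows that the number of bounded regions is the rank of $\mathsf Z$. A generic linear function attains its maxima on distinct regions at distinct vertices, and distinct vertices of the finite arrangement have distinct types. The matrix of the $\mathsf n(\Omega)$ thus has a triangular maximal minor with diagonal entries $\pm1$. So these vectors span a saturated sublattice of full rank in $\mathsf Z$, that is, all of $\mathsf Z$.

By Kook--Reiner--Stanton \cite{KRS}, the combinatorial Laplacians of the independence complex of a matroid have integer eigenvalues. On $\mathsf C$ the Laplacian is $\mathsf D=\partial^*\partial$. Its eigenvalues are at most $|E|$, since $\partial$ is contraction with a vector of norm $|E|^{1/2}$. The orthogonal projection onto $\mathsf Z\otimes\BQ$ is therefore
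\[
\prod_{t=1}^{|E|}\Big(1-\frac{\mathsf D}{t}\Big).
\]
It is defined over $\Lambda$ by (\ref{edges}). Hence $\mathsf Z\otimes\Lambda$ is an orthogonal direct summand of the unimodular module $\mathsf C\otimes\Lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{nodalform}}
By Lemmas \ref{local} and \ref{cycles}, the map $\pm\varphi$ is the composite of a surjection onto $\mathsf Z\otimes\Lambda$, an isomorphism onto $(\mathsf Z\otimes\Lambda)^\vee$, and the transpose of that surjection. The transpose is a split injection. \qed

\section{Proofs of the main theorems and of their consequences}

\subsection{Proof of Theorem \ref{thmA}}
Assume (i). By Propositions \ref{torus} and \ref{severi}, the pair $(h,\eta)$ is regular. Theorem \ref{criterion} gives (ii) and the absence of torsion, and Deligne's theorem gives the splitting.

Assume (ii). Over a general point of $B^\circ$ the fiber is a real torus of dimension $2r$, and $\eta^r$ must generate its top cohomology. The $r$-th power of an alternating $2$-form in $2r$ variables is $r!$ times its Pfaffian. So $r!$ is invertible. \qed

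\subsection{Proof of Theorem \ref{thmB}}
We work over $\BZ[1/N]$ with $r!$ invertible. Proposition \ref{forms} then covers fields by base change.

(a) Let $Z$ be a stratum of positive codimension, and let $b\in Z$ be general. If $\CC_b$ is not integral, then $a(b)>r-c$ by Proposition \ref{severi}. If it is integral, then $h^{-1}(b)$ is the compactified Jacobian of an integral locally planar curve, which is irreducible \cite{AIK}. In both cases the source and the target of $\varphi_Z$ vanish, by Proposition \ref{forms}(b). By Proposition \ref{forms}(c), each $\pH^{i-r}(K)$ is the intermediate extension of its restriction to $B^\circ$. That restriction is $\bigwedge^i\mathbb V[\dim B]$, because over $B^\circ$ the map $h$ is a torsor under the relative Jacobian.

(b) By the decomposition theorem over $\BQ$ \cite{BBD}, the map (\ref{total}) is rationally bijective. It is nonzero exactly when $\overline Z$ is a rational support. For all other strata, Proposition \ref{forms}(a) shows that the source and the target of (\ref{total}) vanish over $\BZ[1/N]$ and over every field to which it maps. This excludes simple subobjects and quotients with support $\overline Z$.

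(c) By \cite{dCHM}, every rational support which meets the reduced locus is the locus of unions of spectral curves of degrees $n_1,\dots,n_s$, for some partition of $n$. In view of the proof of (b), it suffices to show that $\varphi_Z$ is bijective on the corresponding strata. For $s=1$ it is the identity. For $s\geq2$ it is a map of free modules which is rationally bijective, so it is injective with torsion cokernel. That cokernel is a direct summand of $\mathrm{coker}(\varphi)$, and so vanishes by Proposition \ref{nodalform}. We conclude by Proposition \ref{forms}(c). \qed

\subsection{Proofs of Corollaries \ref{corA} and \ref{corB}}
The right-hand side of Theorem \ref{thmB}(a) depends only on the family of curves. Together with proper base change, this gives Corollary \ref{corA}.

In the situation of Corollary \ref{corB}, Theorem \ref{thmB} shows that $\mathrm{IC}(\bigwedge^i\mathbb V)[-\dim B-i]$ is a direct summand of $Rh_*\Lambda$ near $b$. Its stalk at $b$ in degree $i$ is $H^0(U\cap B^\circ,\bigwedge^i\mathbb V)$. The inclusion of this summand is a section of the specialization map. \qed

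\begin{thebibliography}{dCHM}
\bibitem[AC]{AC} E. Arbarello, M. Cornalba, \emph{Footnotes to a paper of Beniamino Segre}, Math. Ann. 256 (1981).
\bibitem[AIK]{AIK} A. Altman, A. Iarrobino, S. Kleiman, \emph{Irreducibility of the compactified Jacobian}, in: Real and complex singularities (Oslo, 1976).
\bibitem[Al]{Al} V. Alexeev, \emph{Compactified Jacobians and Torelli map}, Publ. RIMS 40 (2004).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Bj]{Bj} A. Bj\"orner, \emph{The homology and shellability of matroids and geometric lattices}, in: Matroid applications, Cambridge Univ. Press, 1992.
\bibitem[Ch]{Ch} Z. Chen, \emph{Full support for the degree-zero Hitchin morphism}, arXiv:2611.32052.
\bibitem[CL]{CL} P.-H. Chaudouard, G. Laumon, \emph{Un th\'eor\`eme du support pour la fibration de Hitchin}, Ann. Inst. Fourier 66 (2016).
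\bibitem[dCHM]{dCHM} M. A. de Cataldo, J. Heinloth, L. Migliorini, \emph{A support theorem for the Hitchin fibration: the case of $\mathrm{GL}_n$ and $K_C$}, J. Reine Angew. Math. 780 (2021).
\bibitem[dCM]{dCM} M. A. de Cataldo, L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
\bibitem[De]{De} P. Deligne, \emph{D\'ecompositions dans la cat\'egorie d\'eriv\'ee}, in: Motives, Proc. Sympos. Pure Math. 55 (1994).
\bibitem[HS]{HS} T. Hausel, E. Swartz, \emph{Intersection forms of toric hyperk\"ahler varieties}, Proc. Amer. Math. Soc. 134 (2006).
\bibitem[JMW]{JMW} D. Juteau, C. Mautner, G. Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. 27 (2014).
\bibitem[KRS]{KRS} W. Kook, V. Reiner, D. Stanton, \emph{Combinatorial Laplacians of matroid complexes}, J. Amer. Math. Soc. 13 (2000).
\bibitem[La]{La} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).
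\bibitem[MM]{MM} M. Mauri, L. Migliorini, \emph{Hodge-to-singular correspondence for reduced curves}, arXiv preprint (2022).
\bibitem[MS]{MS} D. Maulik, J. Shen, \emph{Cohomological $\chi$-independence for moduli of one-dimensional sheaves and moduli of Higgs bundles}, Geom. Topol. 27 (2023).
\bibitem[Ng]{Ng} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Ni]{Ni} N. Nitsure, \emph{Moduli space of semistable pairs on a curve}, Proc. London Math. Soc. 62 (1991).
\bibitem[OS]{OS} T. Oda, C. S. Seshadri, \emph{Compactifications of the generalized Jacobian variety}, Trans. Amer. Math. Soc. 253 (1979).
\bibitem[Wi]{Wi} G. Williamson, \emph{Schubert calculus and torsion explosion}, J. Amer. Math. Soc. 30 (2017).
\bibitem[Yu]{Yu} Y. Yuan, \emph{Sheaves on non-reduced curves in a projective surface}, Sci. China Math. 66 (2023).
\bibitem[Za]{Za} T. Zaslavsky, \emph{Facing up to arrangements}, Mem. Amer. Math. Soc. 154 (1975).
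\end{thebibliography}

\end{document}
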